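\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\Om}{\Omega}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}

\begin{document}

\title[Weighted Sobolev constants and Kohler-Jobin inequalities]{Weighted Sobolev constants, Kohler-Jobin inequalities and the Brezis-Nirenberg threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lambda_q(\Om)$ be the best constant of the Sobolev $(q,p)$-inequality, where $1<p<\infty$ and $0<q<p^*$. We prove that, in the symmetrization of any weighted $(q,p)$-inequality, the ball of the same volume as $\Om$ may be replaced by the smaller ball with the same $\lambda_q$. It follows that the ball minimizes $\lambda_{q_2}$ among all open sets with prescribed $\lambda_{q_1}$ whenever $q_1<q_2$. This was known for $q_1=1$. It also follows that the Brezis-Nirenberg threshold of every bounded domain in $\R^3$ is at least one quarter of its first Dirichlet eigenvalue. Finally, we obtain Chiti's comparison theorem for Sobolev extremals for every $q$, and a sharp Moser-Trudinger bound in terms of the first eigenvalue.
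\end{abstract}

\maketitle

\section{Introduction}
Several classical quantities of mathematical physics are best constants in Sobolev inequalities, and comparing them with their values for a ball is a central theme of P\'olya-Szeg\H o \cite{PS}. Let $\Om\subset\R^N$ be a nonempty open set, $N\geq2$, $1<p<\infty$ and $0<q<p^*$. For a measurable $f\geq0$, we denote by $\lambda_q(\Om,f)$ the largest constant $C\geq 0$ such that
\begin{equation}\label{sob}
C\left(\int_\Om|u|^qf\,dx\right)^{\frac pq}\leq\int_\Om|\nabla u|^p\,dx,\quad\forall\,u\in W_0^{1,p}(\Om),
\end{equation}
and we write $\lambda_q(\Om)=\lambda_q(\Om,1)$. For $p=2$, the number $\lambda_1(\Om)^{-1}$ is the torsional rigidity, and $\Lambda(\Om):=\lambda_2(\Om)$ is the first Dirichlet eigenvalue of the Laplacian. See Carroll-Ratzkin \cite{CR1} for the scale of constants between them. By the Faber-Krahn inequality, the ball minimizes each $\lambda_q$ among sets of given volume.

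P\'olya and Szeg\H o conjectured that the disc also minimizes $\Lambda$ among planar sets of given torsional rigidity. Kohler-Jobin \cite{KJ1,KJ3} proved this by means of a new rearrangement. Brasco \cite{Br} extended her method to show that, for all $p$ and $1<q<p^*$, the ball minimizes $\lambda_q$ when $\lambda_1$ is prescribed. This inequality is a step in the sharp quantitative Faber-Krahn inequality of Brasco-De Philippis-Velichkov \cite{BDV}. The rearrangement depends on the linearity of the torsion problem in its right-hand side. As far as we know, the following problem has remained open for $q_1\neq1$:
$$
\text{for }q_1<q_2,\text{ does the ball minimize }\lambda_{q_2}\text{ among sets with prescribed }\lambda_{q_1}?\leqno{(\mathcal K)}
$$

A question of the same type arises at the critical exponent. Let $N=3$, $p=2$, and let $S$ be the Sobolev constant of $\R^3$. The Brezis-Nirenberg threshold $\Lambda^*(\Om)$ is the largest $\mu$ such that
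$$
\int_\Om|\nabla u|^2\,dx\geq S\|u\|_6^2+\mu\|u\|_2^2,\quad\forall\,u\in W_0^{1,2}(\Om).
$$
In a smooth bounded domain, it is the threshold for the existence of minimizing solutions of $-\Delta u=\mu u+u^5$, see Brezis-Nirenberg \cite{BN} and Druet \cite{Dr}. For a ball, $\Lambda^*=\Lambda/4$. For general $\Om$, symmetrization gives $\Lambda^*(\Om)\geq\Lambda(\Om^\sharp)/4$, where $\Om^\sharp$ is the ball of the same volume \cite{BN}. The stronger question is:
$$
\text{is }\Lambda^*(\Om)\geq\Lambda(\Om)/4\text{ for every }\Om\subset\R^3?\leqno{(\mathcal B)}
$$
To our knowledge, the conjecture that the ball minimizes $\Lambda^*/\Lambda$ goes back to Bandle-Flucher \cite{BF}. See Budd-Humphries \cite{BH} for numerical evidence.

Closely related are the reverse H\"older inequalities for extremals, which began with Payne-Rayner \cite{PR} and Kohler-Jobin \cite{KJ2}. Chiti \cite{Ch} derived them, for $q=p=2$, from a comparison with the ball of the same eigenvalue. This was extended to $q=p$ by Alvino-Ferone-Trombetti \cite{AFT}, and to exponents $1\leq q\leq p$ in van den Berg \cite{vdB}, Carroll-Ratzkin \cite{CR3} and Hu-Dai \cite{HD}. For $q>p$ we know only of inequalities between particular norms, as in \cite{CR2}.

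For $0<q<1$, extremals of \eqref{sob} solve a singular equation, see Anello-Faraci-Iannizzotto \cite{AFI}. Garain-Ukhlov \cite{GU} studied the weighted inequality in this range for mixed local and nonlocal energies. They read off the best constant from the associated equation, and they used H\"older's inequality, with a weight built from the solution, to pass from one exponent to another.

\subsection*{Our contribution:}
We answer $(\mathcal K)$ and $(\mathcal B)$ affirmatively (Theorems \ref{kj} and \ref{bn}). As in \cite{GU}, a change of exponent is traded for a change of weight, and the weighted constant is studied through the equation of its extremal. In this way both problems reduce to one comparison of weighted constants with a \emph{fixed} exponent (Theorem \ref{main}). For $q=1$, that comparison is essentially contained in the rearrangement of \cite{KJ3,Br}. It also gives Chiti's theorem for all $0<q<p^*$ (Theorem \ref{chiti}) and a sharp Moser-Trudinger bound (Corollary \ref{mt}).

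To prove the comparison, we pass to one dimension by the classical method of prescribed level sets \cite{PS,Ta}. For $q\leq p$, we combine a gluing argument in the spirit of \cite{Ch} with a deformation of the weight. For $q>p$, that gluing gives no information and extremals need not be unique. Here we optimize over the coefficient of the one-dimensional problem. The main step is Lemma \ref{ratio}, which orders the extremals for two different weights. It uses Keller's formulation in terms of potentials \cite{Ke} and an exchange argument of the kind familiar from monotone comparative statics \cite{To}.

We treat only the local energy. In $(\mathcal B)$, we make no claim about the equality case or about solutions that are not minimizing.

\subsection*{Organization:}
Section 2 contains some known facts and the main results. The one-dimensional problem is set up in Section 3 and is studied for $q\leq p$ and $q>p$ in Sections 4 and 5. The main results are proved in Section 6. The reduction to one dimension is carried out in Section 7.

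\subsection*{Notations:}
\begin{itemize}
\item $p'=p/(p-1)$. We set $p^*=Np/(N-p)$ if $p<N$, and $p^*=\infty$ otherwise.
\item $B_R$ is the ball of radius $R$ centered at the origin, and $\omega_N=|B_1|$.
\item Functions on $\Om$ are extended by zero, and $\|u\|_m=(\int|u|^m)^{1/m}$ for all $m>0$.
\item $u^*(s)=\inf\{t\geq0:|\{|u|>t\}|\leq s\}$ and $u^\sharp(x)=u^*(\omega_N|x|^N)$.
\item Integrals in one variable without limits are taken over $(0,L)$.
\end{itemize}

\section{Preliminaries and main results}
By scaling, $\lambda_q(B_R)=R^{-\alpha_q}\lambda_q(B_1)$, where $\alpha_q=p-N+Np/q>0$. Hence
$$
R_q(\Om):=\left(\frac{\lambda_q(B_1)}{\lambda_q(\Om)}\right)^{1/\alpha_q}\in(0,\infty]
$$
is the radius of the ball with the same $\lambda_q$ as $\Om$.

If $\Om$ is bounded, Rellich's theorem gives a nonnegative extremal $u$ of $\lambda_q(\Om)$. Since adding a nonnegative function to $u$ does not decrease $\|u\|_q$, we have $-\Delta_pu\geq0$ weakly. Therefore, if $\Om$ is also connected, $u>0$ quasi-everywhere in $\Om$, see \cite{HKM}.

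For the next lemma, see \cite[Chapter 2]{BS}.

\begin{Lemma}\label{HL}
For measurable $f\geq0$ and $u$, we have $\int_{\R^N}|u|^qf\,dx\leq\int_0^\infty(u^*)^qf^*\,ds$. Moreover, let $a,b\geq0$ be nonincreasing and integrable on $(0,L)$, and let $\int_0^sa\leq\int_0^sb$ for all $s$, with equality for $s=L$. Then $\int\Psi(a)\leq\int\Psi(b)$ for every continuous convex $\Psi$ on $[0,\infty)$.
\end{Lemma}

The following result is from \cite{BN}.

\begin{Lemma}\label{BNball}
For a ball $B\subset\R^3$, we have $\Lambda^*(B)=\Lambda(B)/4$.
\end{Lemma}

\subsection*{Statement of the main results:}
We begin with the comparison of weighted constants.

\begin{Theorem}\label{main}
Let $1<p<\infty$ and $0<q<p^*$. Let $\Om\subset\R^N$ be open, and let $B=B_R$ satisfy $\lambda_q(B)\leq\lambda_q(\Om)$. Then, for every measurable $f\geq0$ on $\R^N$,
$$
\lambda_q(\Om,f)\geq\lambda_q(B,f^\sharp).
$$
\end{Theorem}

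Only the values of $f^\sharp$ in $B$ enter the right-hand side, and $|B|$ may be much smaller than $|\Om|$. Next, we solve $(\mathcal K)$.

\begin{Theorem}\label{kj}
Let $1<p<\infty$ and $0<q_1<q_2<p^*$. For every open set $\Om\subset\R^N$, we have $R_{q_2}(\Om)\leq R_{q_1}(\Om)$, that is,
\begin{equation}\label{kjin}
\left(\frac{\lambda_{q_2}(\Om)}{\lambda_{q_2}(B_1)}\right)^{1/\alpha_{q_2}}\geq\left(\frac{\lambda_{q_1}(\Om)}{\lambda_{q_1}(B_1)}\right)^{1/\alpha_{q_1}}.
\end{equation}
If $\Om$ is bounded and connected, equality holds if and only if $\Om$ is a ball from which a set of zero $p$-capacity has been removed.
\end{Theorem}

\begin{Remark}
For bounded $\Om$, H\"older's inequality and a fixed positive test function show that $\lambda_q(\Om)^{-q/p}\to|\Om|$ as $q\to0$. Thus $R_q(\Om)$ tends to the radius of $\Om^\sharp$, and the Faber-Krahn inequalities are the endpoint $q_1=0$ of \eqref{kjin}. A comparison radius that is monotone in a different parameter appears in \cite{KJ2}.
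\end{Remark}

The answer to $(\mathcal B)$ is as follows.

\begin{Theorem}\label{bn}
For every open set $\Om\subset\R^3$ and every $u\in W_0^{1,2}(\Om)$,
$$
\int_\Om|\nabla u|^2\,dx\geq S\|u\|_6^2+\frac{\Lambda(\Om)}4\|u\|_2^2.
$$
The factor $1/4$ is optimal for balls.
\end{Theorem}

For extremals, we have the following comparison.

\begin{Theorem}\label{chiti}
Let $1<p<\infty$ and $0<q<p^*$. Let $\Om$ be a bounded open set and $B=B_{R_q(\Om)}$. Let $u\geq0$ be an extremal of $\lambda_q(\Om)$ with $\|u\|_q=1$. Then $\lambda_q(B)$ has a unique nonnegative, radially nonincreasing extremal $z$ with $\|z\|_q=1$, and
\begin{equation}\label{maj}
\int_0^s(u^*)^q\,dt\leq\int_0^s(z^*)^q\,dt,\quad\forall\,s>0.
\end{equation}
In particular, $\|u\|_m\leq\|z\|_m$ for $q<m\leq\infty$, and $\|u\|_m\geq\|z\|_m$ for $0<m<q$.
\end{Theorem}

Finally, powers may be replaced by convex functions.

\begin{Corollary}\label{mt}
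Under the hypotheses of Theorem \ref{main}, let $\Psi\in C^1([0,\infty))$ be convex and nondecreasing with $\Psi(0)=0$. Then
$$
\sup_{\substack{u\in W_0^{1,p}(\Om)\\ \|\nabla u\|_p\leq1}}\int_\Om\Psi(|u|^q)\,dx\leq\sup_{\substack{w\in W_0^{1,p}(B)\\ \|\nabla w\|_p\leq1}}\int_B\Psi(|w|^q)\,dx.
$$
In particular, let $N=p=2$, and let $J(\Om)$ be the supremum of $\int_\Om(e^{4\pi u^2}-1)\,dx$ over the same class. If $\Lambda(\Om)>0$, then $\Lambda(\Om)J(\Om)\leq\Lambda(B_1)J(B_1)$.
\end{Corollary}

The finiteness of $J(\Om)$ when $\Lambda(\Om)>0$ is known from Battaglia-Mancini \cite{BM}. The corollary identifies the optimal constant.

\section{Preliminaries for the one-dimensional problem}
In Sections 3--5, we fix $L>0$ and $0<q<p^*$. We put
$$
\sigma(s)=\big(N\omega_N^{1/N}s^{1-1/N}\big)^{-p'},\qquad\sigma_\ell=\sigma\chi_{(0,\ell)},\qquad\Theta(s)=\Big(\int_s^L\sigma\Big)^{1/p'}.
$$
Near $0$, the function $\Theta$ behaves like $s^{-1/p^*}$ if $p<N$, and it grows at most logarithmically otherwise. Hence $\Theta\in L^m(0,L)$ for every $m<p^*$.

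Let $\mathcal R$ be the set of measurable functions $r$ on $(0,L)$ with $0\leq r\leq\sigma$. For $r\in\mathcal R$, let $\ell(r)$ be the least $\ell$ such that $r=0$ a.e. in $(\ell,L)$. Let $X_r$ consist of the functions
$$
v(s)=\int_s^Lhr\,dt,\qquad h\geq0,\qquad\E_r(v):=\int h^pr=\int_{\{r>0\}}|v'|^pr^{1-p}<\infty.
$$
If $r\leq\tilde r$, then $X_r\subset X_{\tilde r}$ and $\E_{\tilde r}\leq\E_r$ on $X_r$. H\"older's inequality gives $v\leq\Theta\,\E_r(v)^{1/p}$. For bounded $f\geq0$, we define
$$
M(r,f)=\sup\Big\{\int fv^q:v\in X_r,\ \E_r(v)\leq1\Big\},\qquad\lambda(r,f)=M(r,f)^{-p/q}.
$$
Then
\begin{equation}\label{cont}
|M(r,f)-M(r,g)|\leq\int|f-g|\,\Theta^q.
\end{equation}

\begin{Lemma}\label{comp}
A sequence in $X_r$ with bounded $\E_r$ has a subsequence that converges pointwise and in $L^q$ to an element of $X_r$, and $\E_r$ is lower semicontinuous along it. In particular, $M(r,f)$ is attained.
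\end{Lemma}
\begin{proof}
Choose a subsequence whose densities $h$ converge weakly in $L^p(r\,ds)$. This gives pointwise convergence, and a multiple of $\Theta^q$ is an integrable majorant.
\end{proof}

We call $f$ \emph{regular} if it is continuous and positive on $[0,L]$. For regular $f$ and $r\neq0$, a \emph{normalized extremal} for $(r,f)$ is a function $v\in X_r$ with $\int fv^q=1$ and $\E_r(v)=\lambda(r,f)$. The next lemma gives its equation, which is singular when $q<1$.

\begin{Lemma}\label{EL}
Let $v$ be a normalized extremal for $(r,f)$, with density $h$, and let $\lambda=\lambda(r,f)$. Then $v>0$ in $(0,\ell(r))$, and
\begin{equation}\label{ode}
-v'=r(\lambda G)^{\frac1{p-1}}\ \text{ a.e. in }(0,\ell(r)),\qquad G(s):=\int_{(0,s)\cap\{v>0\}}fv^{q-1}.
\end{equation}
Moreover, for $0<t<\ell(r)$,
\begin{equation}\label{en}
\int_0^th^pr=\lambda\Big(\int_0^tfv^q-v(t)G(t)\Big),\qquad\int_t^Lh^pr=\lambda\Big(\int_t^Lfv^q+v(t)G(t)\Big).
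\end{equation}
\end{Lemma}
\begin{proof}
Let $A\subset(0,L]$ be compact and $v_A(s)=\int_s^L\chi_Ar$. For $\epsilon\geq0$,
$$
\int(h+\epsilon\chi_A)^pr\geq\lambda\Big(\int f(v+\epsilon v_A)^q\Big)^{p/q},
$$
with equality at $\epsilon=0$. The difference quotients of the integrand on the right are nonnegative. So Fatou's lemma and Tonelli's theorem give
$$
\int_Ah^{p-1}r\geq\lambda\int_{\{v>0\}}fv^{q-1}v_A=\lambda\int_AGr.
$$
Hence $h^{p-1}\geq\lambda G>0$ a.e. in $\{r>0\}$, and therefore $v>0$ in $(0,\ell(r))$. On the other hand, $\lambda\int hGr=\lambda\int fv^q=\int h^pr$. Thus $h^{p-1}=\lambda G$ a.e. in $\{r>0\}$, which is \eqref{ode}. By Tonelli's theorem,
$$
\int_t^LhGr=\int_0^{\ell(r)}f(\tau)v(\tau)^{q-1}v(\max\{\tau,t\})\,d\tau=v(t)G(t)+\int_t^Lfv^q.
$$
This is the second identity in \eqref{en}. The first follows by subtraction.
\end{proof}

We call $G$ the \emph{flux} of $v$. It is finite and continuous in $(0,\ell(r))$. The coefficients $\sigma_\ell$ correspond to balls.

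\begin{Lemma}\label{ball}
Let $B=B_R$ and $\ell=|B|\leq L$. Then $\lambda(\sigma_\ell,1)=\lambda_q(B)$, and $\lambda(\sigma_\ell,f^*)\geq\lambda_q(B,f^\sharp)$ for bounded $f\geq0$.
\end{Lemma}
\begin{proof}
If $v\in X_{\sigma_\ell}$, then $w(x)=v(\omega_N|x|^N)$ belongs to $W_0^{1,p}(B)$ and $\int_B|\nabla w|^p\,dx=\E_{\sigma_\ell}(v)$. This proves the second assertion and one half of the first. Conversely, for $0\leq w\in W_0^{1,p}(B)$, Theorem \ref{red}(a) gives $\E_{\sigma_\ell}(w^*)\leq\int_B|\nabla w|^p\,dx$.
\end{proof}

\section{Preliminaries for the comparison result in the case $q\leq p$}
Throughout this section, $0<q\leq p$ and $0<\ell<L$. We first compare extremals when the two constants agree.

\begin{Lemma}\label{glue}
Let $f$ be regular, $r\in\mathcal R$ and $\lambda(r,f)=\lambda(\sigma_\ell,f)=\lambda$. Let $v$ and $z$ be normalized extremals for $(r,f)$ and $(\sigma_\ell,f)$. Then
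$$
D(s):=\int_0^sf(v^q-z^q)\leq0,\quad 0\leq s\leq L.
$$
If $D\equiv0$, then $r=\sigma_\ell$.
\end{Lemma}
\begin{proof}
Let $G$ and $Z$ be the fluxes of $v$ and $z$. We have $D(0)=D(L)=0$, and $D$ is nondecreasing on $[\ell,L]$. Suppose that $D$ has a positive maximum at $s_0$. Then $0<s_0<\ell$ and $v(s_0)=z(s_0)=:t>0$.

We claim that $G(s_0)\geq Z(s_0)$. Otherwise, \eqref{ode} and $r\leq\sigma$ give $v'>z'$ a.e. in a right neighborhood of $s_0$. Then $D$ increases there, which is impossible.

Let $w=v$ in $(0,s_0]$ and $w=z$ in $[s_0,L]$. Then $w\in X_{\sigma_\ell}$ and $\int fw^q=1+D(s_0)$. By \eqref{en},
\begin{equation}\label{glue1}
\lambda(1+D(s_0))^{p/q}\leq\E_{\sigma_\ell}(w)\leq\lambda\big(1+D(s_0)-t(G(s_0)-Z(s_0))\big)\leq\lambda(1+D(s_0)).
\end{equation}
For $q<p$, this is a contradiction.

For $q=p$, equality holds throughout \eqref{glue1}. So $G(s_0)=Z(s_0)$, and $w$ is a multiple of a normalized extremal for $(\sigma_\ell,f)$. By homogeneity, the pairs $(w,G)$ and $(z,Z)$ both solve
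$$
a'=-\sigma(\lambda b)^{\frac1{p-1}},\qquad b'=fa^{p-1}\quad\text{in }(0,s_0],
$$
with the same data at $s_0$. This system is locally Lipschitz for $a,b>0$. Hence $v=w=z$ in $(0,s_0]$, contrary to $D(s_0)>0$.

Finally, if $D\equiv0$, then $v=z$ and $G=Z$. Lemma \ref{EL} gives $\ell(r)=\ell$ and $r=\sigma$ a.e. in $(0,\ell)$.
\end{proof}

Now we deform the weight.

\begin{Lemma}\label{sub}
Let $f$ be regular and strictly decreasing. If $r\in\mathcal R$ and $M(r,1)\leq M(\sigma_\ell,1)$, then $M(r,f)\leq M(\sigma_\ell,f)$.
\end{Lemma}
\begin{proof}
Suppose not, so that $r\neq0$ and $r\neq\sigma_\ell$. Put $f_\tau=1+\tau(f-1)$. By \eqref{cont}, the function $M(r,f_\tau)-M(\sigma_\ell,f_\tau)$ is continuous on $[0,1]$. It has a last zero $\tau_0<1$ and is positive on $(\tau_0,1]$.

Let $z$ attain $M(\sigma_\ell,f_{\tau_0})$, and let $v_\tau$ attain $M(r,f_\tau)$. For $\tau>\tau_0$,
$$
\int f_\tau(v_\tau^q-z^q)>0,\qquad\int f_{\tau_0}(v_\tau^q-z^q)\leq0.
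$$
Subtracting, we get $\int(f-1)(v_\tau^q-z^q)>0$. Let $\tau\downarrow\tau_0$. By Lemma \ref{comp}, we obtain a function $v$ attaining $M(r,f_{\tau_0})$ with
\begin{equation}\label{sub1}
\int(f-1)(v^q-z^q)\geq0.
\end{equation}

The functions $v$ and $z$ are the same multiple of normalized extremals. By Lemma \ref{glue}, $D(s)=\int_0^sf_{\tau_0}(v^q-z^q)$ is nonpositive, vanishes at $0$ and $L$, and is not identically zero. The function $\psi=(f-1)/f_{\tau_0}$ is strictly decreasing. Therefore
$$
\int(f-1)(v^q-z^q)=\int\psi D'=-\int D\,d\psi<0,
$$
which contradicts \eqref{sub1}.
\end{proof}

\section{Preliminaries for the comparison result in the case $q>p$}
Throughout this section, $p<q<p^*$ and $0<\ell<L$. For regular $f$, let
$$
\m{G}_f=\Big\{G(s)=\int_0^sfg:\ g\geq0,\ \int fg^{q'}\leq1\Big\},\qquad\Phi(r,f)=\max_{G\in\m{G}_f}\int rG^{p'}.
$$
The set $\m{G}_f$ is compact in $C([0,L])$, and its elements satisfy $G(s)\leq Cs^{1/q}$. Since $q<p^*$, the function $\sigma(s)s^{p'/q}$ is integrable. Hence $\{\sigma G^{p'}:G\in\m{G}_f\}$ is compact in $L^1(0,L)$. We give $\mathcal R$ the weak$^*$ topology of the quotients $r/\sigma\in L^\infty$. Then $\mathcal R$ is compact and $\Phi(\cdot,f)$ is continuous on it.

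\begin{Lemma}\label{dual}
For $r\neq0$, we have $\Phi(r,f)=\lambda(r,f)^{-1/(p-1)}$. The maximizers $G$ are exactly the fluxes of the normalized extremals for $(r,f)$.
\end{Lemma}
\begin{proof}
Write $\Phi=\Phi(r,f)$ and $\lambda=\lambda(r,f)$. If $v\in X_r$ has density $h$, then $\int fgv=\int hGr$. Maximizing over $g$ and $h$ in the two possible orders gives $\lambda^{-1/p}=\Phi^{1/p'}$. By \eqref{ode}, the flux of a normalized extremal satisfies $\int rG^{p'}=\lambda^{1-p'}=\Phi$.

Conversely, let $G$ be a maximizer and $h=G^{1/(p-1)}$. Then $\E_r(v)=\Phi$ and
$$
\Phi=\int fgv\leq\Big(\int fv^q\Big)^{1/q}\leq(\Phi/\lambda)^{1/p}=\Phi.
$$
So $v/\Phi$ is a normalized extremal. Equality in H\"older's inequality gives $g=(v/\Phi)^{q-1}$.
\end{proof}

The following lemma is the main step. It holds for every pair of extremals.

\begin{Lemma}\label{ratio}
Let $0\neq r\in\mathcal R$, and let $f$ be regular and strictly decreasing. Let $G_1$ and $G_2$ be the fluxes of normalized extremals $v_1$ for $(r,1)$ and $v_2$ for $(r,f)$. Then $G_2/G_1$ is strictly decreasing in $(0,\ell(r))$.
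\end{Lemma}
\begin{proof}
Put $f_1=1$, $f_2=f$ and $\gamma=q/(q-p)>1$. Let $c_i=\lambda(r,f_i)$. In $(0,\ell(r))$, define the continuous functions
$$
V_i=c_if_iv_i^{q-p},\qquad y_i=c_iG_iv_i^{1-p}.
$$
We extend $V_i$ by zero. Then $V_i\in L^\gamma$ and $\int f_i^{1-\gamma}V_i^\gamma=c_i^\gamma$.

\textbf{Step 1.} Let $W\geq0$ belong to $L^\gamma$, and suppose that $\E_r(w)\leq\int Ww^p$ for some $0\neq w\in X_r$. By H\"older's inequality,
$$
c_i\Big(\int f_iw^q\Big)^{p/q}\leq\E_r(w)\leq\Big(\int f_i^{1-\gamma}W^\gamma\Big)^{1/\gamma}\Big(\int f_iw^q\Big)^{p/q}.
$$
Hence
\begin{equation}\label{keller}
\int f_i^{1-\gamma}W^\gamma\geq\int f_i^{1-\gamma}V_i^\gamma.
\end{equation}
The inequality is strict if $\E_r(w)<\int Ww^p$.

Next, suppose that $w$ is a positive multiple of $v_i$ on $(t,b)\subset(0,\ell(r))$. By \eqref{en}, the contribution of this interval to $\E_r(w)$ is
\begin{equation}\label{piece}
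\int_t^bV_iw^p+y_i(t)w(t)^p-y_i(b)w(b)^p.
\end{equation}
Here a boundary term is omitted if $t=0$ or $b=\ell(r)$.

\textbf{Step 2.} We claim that $y_1\leq y_2$. Otherwise, let $(a,b)$ be a component of $\{y_1>y_2\}$. Then $y_1=y_2$ at each endpoint that lies in $(0,\ell(r))$.

Fix $t\in(a,b)$. Let $w$ be continuous and equal to positive multiples of $v_1$, $v_2$, $v_1$ on $(0,t)$, $(t,b)$, $(b,\ell(r))$ respectively, the last interval being possibly empty. Let $W=V_2$ on $(t,b)$ and $W=V_1$ elsewhere. Then $w\in X_r$, and \eqref{piece} gives
$$
\E_r(w)=\int Ww^p-(y_1(t)-y_2(t))w(t)^p<\int Ww^p.
$$
By the strict form of \eqref{keller} with $i=1$,
$$
H(t):=\int_t^b(V_2^\gamma-V_1^\gamma)>0,\quad a<t<b.
$$

Now glue in the same way a multiple of $v_1$ on $(a,b)$ to multiples of $v_2$ outside $(a,b)$. Let $W=V_1$ on $(a,b)$ and $W=V_2$ elsewhere. This time all boundary terms cancel. With $\kappa=f^{1-\gamma}$, inequality \eqref{keller} for $i=2$ gives
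$$
0\geq\int_a^b\kappa(V_2^\gamma-V_1^\gamma)=\kappa(a)H(a)+\int_a^bH\,d\kappa.
$$
The right-hand side is positive, because $\kappa$ is positive and strictly increasing. This proves the claim.

\textbf{Step 3.} By \eqref{ode}, $(\log v_i)'=-ry_i^{1/(p-1)}$. So $v_2/v_1$ is nonincreasing by Step 2. Since $q>1$, the quotient $G_2'/G_1'=f(v_2/v_1)^{q-1}$ is strictly decreasing. As $G_1(0)=G_2(0)=0$, the same is true of $G_2/G_1$.
\end{proof}

\begin{Lemma}\label{super}
The statement of Lemma \ref{sub} holds for $p<q<p^*$.
\end{Lemma}
\begin{proof}
By Lemma \ref{dual}, we may replace $M$ by $\Phi$. Let $\rho$ maximize $\Phi(\cdot,f)$ on the compact set
$$
\mathcal R_0=\{\rho\in\mathcal R:\Phi(\rho,1)\leq\Phi(\sigma_\ell,1)\}.
$$
This set contains $r$ and $\sigma_\ell$, so $\rho\neq0$. We claim that $\rho=\sigma_{\ell(\rho)}$.

Suppose not. Then there are $0<b<\ell(\rho)$, $\eta>0$ and sets of positive measure
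$$
A\subset(\eta,b)\cap\{\rho\leq\sigma-\eta\},\qquad A'\subset(b,\ell(\rho))\cap\{\rho\geq\eta\}.
$$
Fix a maximizer $G_2$ of $\Phi(\rho,f)$. Let $\mathcal M$ be the compact set of all maximizers of $\Phi(\rho,1)$. Put $k=\chi_A-c\chi_{A'}$, where $c>0$ is chosen so that $\int kG_2^{p'}=0$. For $G\in\mathcal M$, the function $Q=(G/G_2)^{p'}$ is strictly increasing in $(0,\ell(\rho))$ by Lemma \ref{ratio}. Thus
$$
\int kG^{p'}=\int kG_2^{p'}(Q-Q(b))<0.
$$
Since $\mathcal M$ is compact, we can decrease $c$ slightly to obtain
\begin{equation}\label{signs}
\int kG_2^{p'}>0,\qquad\int kG^{p'}<0\quad\forall\,G\in\mathcal M.
\end{equation}

For small $\epsilon>0$, we have $\rho+\epsilon k\in\mathcal R$ and $\Phi(\rho+\epsilon k,f)>\Phi(\rho,f)$. By the choice of $\rho$, it follows that $\rho+\epsilon k\notin\mathcal R_0$. In particular, $\Phi(\rho+\epsilon k,1)>\Phi(\rho,1)$. So any maximizer $G_\epsilon$ of $\Phi(\rho+\epsilon k,1)$ satisfies $\int kG_\epsilon^{p'}>0$. Along a sequence $\epsilon\to0$, the functions $G_\epsilon$ converge uniformly to an element of $\mathcal M$. This contradicts \eqref{signs} and proves the claim.

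By Lemma \ref{ball} and scaling, $t\mapsto\Phi(\sigma_t,1)$ is strictly increasing. Hence $\ell(\rho)\leq\ell$, and $\Phi(r,f)\leq\Phi(\rho,f)\leq\Phi(\sigma_\ell,f)$.
\end{proof}

For Theorem \ref{chiti}, we need the uniqueness of the extremal in a ball. This is well known, but we include the short proof.

\begin{Lemma}\label{uniq}
The normalized extremal for $(\sigma_\ell,1)$ is unique.
\end{Lemma}
\begin{proof}
Let $z$ be one, with flux $Z$, and put $\lambda=\lambda(\sigma_\ell,1)$. For $0<t<L$ we have $\int_0^t\sigma Z^{p'}\leq\Phi(\sigma_t,1)$, with equality at $t=\ell$. The right-hand side is a constant multiple of a power of $t$. Differentiating at $t=\ell$, we see that $Z(\ell)>0$ does not depend on $z$.

By \eqref{ode}, $z$ is $C^1$ and strictly decreasing in $(0,\ell]$. As functions of the level $\tau=z(s)$, the pair $(s,Z)$ solves
$$
\frac{ds}{d\tau}=-\frac1{\sigma(s)(\lambda Z)^{1/(p-1)}},\qquad\frac{dZ}{d\tau}=\tau^{q-1}\frac{ds}{d\tau},
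$$
with initial value $(\ell,Z(\ell))$ at $\tau=0$. This system is locally Lipschitz for $s,Z>0$. So $z$ is determined.
\end{proof}

\section{Proof of the main results}
\subsection{Proof of the comparison of weighted constants}
Let $0<q<p^*$, $0<\ell<L$ and $r\in\mathcal R$. A bounded nonincreasing $f\geq0$ is the a.e. limit of a uniformly bounded sequence of regular, strictly decreasing weights. Therefore Lemmas \ref{sub} and \ref{super}, together with \eqref{cont}, give for every such $f$
\begin{equation}\label{oneD}
\lambda(r,1)\geq\lambda(\sigma_\ell,1)\quad\Longrightarrow\quad\lambda(r,f)\geq\lambda(\sigma_\ell,f).
\end{equation}

\textbf{Proof of Theorem \ref{main}:} By truncation and monotone convergence, we may assume that $f$ is bounded. By density and Fatou's lemma, it suffices to consider $0\leq u\in W_0^{1,p}(\Om)\setminus\{0\}$ with bounded support. Put $\ell=|B|$, and fix $L>\ell+|\{u>0\}|$. Let $r$ be the coefficient associated with $u$ by Theorem \ref{red}. By part (b) of that theorem and Lemma \ref{ball},
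$$
\lambda(r,1)\geq\lambda_q(\Om)\geq\lambda_q(B)=\lambda(\sigma_\ell,1).
$$
Hence \eqref{oneD} and Lemma \ref{ball} give $\lambda(r,f^*)\geq\lambda_q(B,f^\sharp)$. By Lemma \ref{HL} and Theorem \ref{red}(a),
$$
\lambda_q(B,f^\sharp)\Big(\int_\Om u^qf\,dx\Big)^{p/q}\leq\lambda_q(B,f^\sharp)\Big(\int f^*(u^*)^q\Big)^{p/q}\leq\E_r(u^*)=\int_\Om|\nabla u|^p\,dx.\qed
$$

\subsection{Proof of the Kohler-Jobin inequalities}
\textbf{Proof of Theorem \ref{kj}:} We may assume that $R_{q_1}(\Om)<\infty$, and we put $B=B_{R_{q_1}(\Om)}$. Let $0\leq u\in W_0^{1,p}(\Om)\setminus\{0\}$ have bounded support, and choose the weight $f=u^{q_2-q_1}$. By H\"older's inequality, every $w\in W_0^{1,p}(B)$ satisfies
$$
\int_B|w|^{q_1}f^\sharp\,dx\leq\|u^\sharp\|_{L^{q_2}(B)}^{q_2-q_1}\,\lambda_{q_2}(B)^{-q_1/p}\|\nabla w\|_p^{q_1}.
$$
Theorem \ref{main} with $q=q_1$ transfers this weighted inequality to $\Om$. Applying it to $u$ itself, we obtain
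\begin{equation}\label{kj1}
\|u\|_{q_2}^{q_2}\leq\|u^\sharp\|_{L^{q_2}(B)}^{q_2-q_1}\,\lambda_{q_2}(B)^{-q_1/p}\|\nabla u\|_p^{q_1}.
\end{equation}
Since $\|u^\sharp\|_{L^{q_2}(B)}\leq\|u\|_{q_2}$, it follows that $\lambda_{q_2}(\Om)\geq\lambda_{q_2}(B)$. This is \eqref{kjin}.

Now let $\Om$ be bounded and connected, and suppose that $\lambda_{q_2}(\Om)=\lambda_{q_2}(B)$. Let $u\geq0$ be an extremal of $\lambda_{q_2}(\Om)$ with $\|u\|_{q_2}=1$. Then \eqref{kj1} forces $u^\sharp=0$ outside $B$. Hence $|\Om|=|\{u>0\}|\leq\ell:=|B|$.

Fix $L>\ell$. The coefficient $r$ of Theorem \ref{red} satisfies $r\leq\sigma_{|\Om|}\leq\sigma_\ell$. So
$$
\lambda_{q_2}(B)\leq\E_{\sigma_\ell}(u^*)\leq\E_r(u^*)=\lambda_{q_2}(\Om)=\lambda_{q_2}(B).
$$
Thus $u^*$ is a normalized extremal for $(\sigma_\ell,1)$ with the exponent $q_2$. By Lemma \ref{EL}, $(u^*)'<0$ a.e. in $(0,\ell)$. The equality of the two energies then gives $r=\sigma_\ell$, and in particular $|\Om|=\ell$.

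By Theorem \ref{red}(c), $\Om$ agrees a.e. with an open ball $B'$ of measure $\ell$. Since $\Om$ is open, $\Om\subset B'$. The function $u$ is then an extremal of $\lambda_{q_2}(B')$, so $u>0$ quasi-everywhere in $B'$. It also vanishes quasi-everywhere outside $\Om$. Hence $B'\setminus\Om$ has zero $p$-capacity. Conversely, removing such a set from a ball does not change $W_0^{1,p}$. \qed

\textbf{Proof of Corollary \ref{mt}:} By Fatou's lemma, it suffices to consider $u\in C_c^\infty(\Om)$ with $\|\nabla u\|_p\leq1$. Put $f=\Psi'(|u|^q)$ on $\R^N$. Then $f$ is bounded and $f^\sharp=\Psi'((u^\sharp)^q)$. Given $\epsilon>0$, Theorem \ref{main} provides $w\in W_0^{1,p}(B)$ with $\|\nabla w\|_p\leq1$ and
$$
\int_{\R^N}|w|^qf^\sharp\,dx\geq\int_{\R^N}|u|^qf\,dx-\epsilon=\int_{\R^N}(u^\sharp)^qf^\sharp\,dx-\epsilon.
$$
By convexity, $\Psi(|w|^q)\geq\Psi((u^\sharp)^q)+f^\sharp(|w|^q-(u^\sharp)^q)$. We integrate this over $\R^N$ and let $\epsilon\to0$. For the last assertion, take $q=2$, $\Psi(t)=e^{4\pi t}-1$ and $\Lambda(B)=\Lambda(\Om)$. The product $\Lambda(B)J(B)$ does not depend on the radius. \qed

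\subsection{Proof of the bound for the Brezis-Nirenberg threshold}
\textbf{Proof of Theorem \ref{bn}:} If $\Lambda(\Om)=0$, the assertion is the Sobolev inequality. Otherwise, choose $B$ with $\Lambda(B)=\Lambda(\Om)$. For $0\neq u\in W_0^{1,2}(\Om)$, put
$$
g=\frac{u^4}{\|u\|_6^4},\qquad f=Sg+\frac{\Lambda(\Om)}4\quad\text{on }\R^3.
$$
Then $f^\sharp=Sg^\sharp+\Lambda(B)/4$ and $\|g^\sharp\|_{3/2}=1$. By H\"older's inequality and Lemma \ref{BNball}, every $w\in W_0^{1,2}(B)$ satisfies
$$
\int_Bw^2f^\sharp\,dx\leq S\|w\|_6^2+\frac{\Lambda(B)}4\|w\|_2^2\leq\int_B|\nabla w|^2\,dx.
$$
So $\lambda_2(B,f^\sharp)\geq1$. Theorem \ref{main} with $p=q=2$ gives $\int_\Om u^2f\,dx\leq\int_\Om|\nabla u|^2\,dx$, which is the required inequality. \qed

\subsection{Proof of the comparison of extremals}
\textbf{Proof of Theorem \ref{chiti}:} Put $\ell=|B|$ and $\lambda=\lambda_q(\Om)$, and fix $L>\ell+|\Om|$. Let $r$ be associated with $u$ by Theorem \ref{red}. Parts (a) and (b) show that $\lambda(r,1)=\lambda=\lambda(\sigma_\ell,1)$ and that $u^*$ is a normalized extremal for $(r,1)$. By Lemma \ref{ball} and its proof, the normalized, radially nonincreasing extremals $z$ of $B$ correspond to the normalized extremals $z^*$ for $(\sigma_\ell,1)$.

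If $q\leq p$, then \eqref{maj} is Lemma \ref{glue} with $f=1$. The same lemma with $r=\sigma_\ell$, applied in both orders, gives the uniqueness of $z$.

Let $q>p$. Then $z$ is unique by Lemma \ref{uniq}. Fix $s\in(0,L)$, and put $f_\epsilon=1+\epsilon\chi_{(0,s)}$. Let $z_\epsilon$ be a function attaining $M(\sigma_\ell,f_\epsilon)$, rescaled so that $\int z_\epsilon^q=1$. By \eqref{oneD}, and by testing $\lambda(r,f_\epsilon)$ with $u^*$,
$$
\lambda\leq\E_{\sigma_\ell}(z_\epsilon)\leq\lambda(r,f_\epsilon)\Big(1+\epsilon\int_0^sz_\epsilon^q\Big)^{p/q}\leq\lambda\left(\frac{1+\epsilon\int_0^sz_\epsilon^q}{1+\epsilon\int_0^s(u^*)^q}\right)^{p/q}.
$$
Hence $\int_0^s(u^*)^q\leq\int_0^sz_\epsilon^q$, and $\E_{\sigma_\ell}(z_\epsilon)\to\lambda$ as $\epsilon\to0$. By Lemmas \ref{comp} and \ref{uniq}, $z_\epsilon\to z^*$ in $L^q$. This proves \eqref{maj}.

The inequalities for the norms follow from Lemma \ref{HL}. We take $\Psi(t)=t^{m/q}$ for $m>q$ and $\Psi(t)=-t^{m/q}$ for $m<q$. The case $m=\infty$ follows by letting $m\to\infty$. \qed

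\section{Appendix}
In this section, we prove the reduction to one dimension. It uses only the coarea formula and the isoperimetric inequality with its equality case, see \cite{Ma}. It does not depend on the preceding lemmas.

\begin{Theorem}\label{red}
Let $0\leq u\in W_0^{1,p}(\Om)\setminus\{0\}$ and $\ell_u:=|\{u>0\}|\leq L$. Then there is $r\in\mathcal R$, with $r\leq\sigma_{\ell_u}$, such that:
\begin{enumerate}
\item[(a)] $u^*\in X_r$ and $\E_r(u^*)=\int_\Om|\nabla u|^p\,dx$;
\item[(b)] $\lambda(r,1)\geq\lambda_q(\Om)$ for every $0<q<p^*$;
\item[(c)] if $r=\sigma_{\ell_u}$, then $\{u>0\}$ agrees a.e. with a ball.
\end{enumerate}
\end{Theorem}
\begin{proof}
\textbf{Step 1.} Let $T=\operatorname{ess\,sup}u$ and $m(t)=|\{u>t\}|$. Let $P(t)$ be the perimeter of $\{u>t\}$ in $\R^N$. We have $\nabla u=0$ a.e. on the preimage of any null set. So the image of the measure $|\nabla u|^p\,dx$ under $u$ has a density $e\in L^1(0,T)$. By the coarea formula and H\"older's inequality,
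$$
\int_t^{t+\epsilon}P\,d\tau\leq\Big(\int_t^{t+\epsilon}e\,d\tau\Big)^{1/p}\big(m(t)-m(t+\epsilon)\big)^{1/p'}.
$$
Hence $P^{p'}\leq e^{1/(p-1)}(-m')$ a.e. The isoperimetric inequality reads $P^{-p'}\leq\sigma(m)$. Therefore $e>0$ and $m'<0$ a.e. in $(0,T)$, and
\begin{equation}\label{iso}
e^{-\frac1{p-1}}\leq P^{-p'}(-m')\leq\sigma(m)(-m').
\end{equation}
In particular, $m$ is strictly decreasing in $(0,T)$, and $u^*(m(t))=t$.

Since $m$ is monotone, the image of $(-m')\,dt$ under $m$ is at most Lebesgue measure on $(0,\ell_u]$. By \eqref{iso}, the image of $e^{-1/(p-1)}dt$ under $m$ is therefore $r\,ds$ for some $0\leq r\leq\sigma_{\ell_u}$.

\textbf{Step 2.} Given a Borel function $h\geq0$, define
$$
\phi(t)=\int_0^th(m(\tau))\,e(\tau)^{-\frac1{p-1}}\,d\tau.
$$
We have $\tau<u^*(s)$ if and only if $m(\tau)>s$. So the definition of $r$ gives
\begin{equation}\label{trans}
\phi(u^*(s))=\int_s^Lhr\,dt=:v(s),\qquad\int_0^T(\phi')^pe\,dt=\int h^pr.
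\end{equation}
The choice $h=e(u^*)^{1/(p-1)}$ gives $\phi(t)=t$, which proves (a).

For any $v\in X_r$, let $\phi_k(t)=\int_0^t\min\{\phi',k\}\,d\tau$. Then $\phi_k(u)\in W_0^{1,p}(\Om)$ and $\int_\Om|\nabla\phi_k(u)|^p\,dx\leq\E_r(v)$. By monotone convergence and \eqref{trans}, $\|\phi_k(u)\|_q\to\|v\|_q$. This proves (b).

\textbf{Step 3.} Let $r=\sigma_{\ell_u}$. Suppose that the isoperimetric inequality is strict for all $t$ in a Borel set $A\subset(0,T)$ of positive measure. Since $m$ is injective, \eqref{iso} gives
$$
\int_{m(A)}r\,ds=\int_Ae^{-\frac1{p-1}}\,dt<\int_A\sigma(m)(-m')\,dt\leq\int_{m(A)}\sigma\,ds.
$$
This is a contradiction. Hence $\{u>t\}$ agrees a.e. with a ball for almost every $t\in(0,T)$. These balls are nested and have bounded volume. Letting $t\to0$, we obtain (c).
\end{proof}

\end{document}
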